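# The counting functions of context-free languages have a computable growth rate and exponent at least −3/2

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $L$ be an infinite context-free language, possibly inherently ambiguous. Let $g_L(n)$ be the number of its words of length $n$ and let $\gamma$ be its growth rate. We prove that $g_L(n)\le n^C\gamma^n$ for all $n\ge2$, and that $g_L(n)\ge c\,n^{-3/2}\gamma^n$ for infinitely many $n$, with $c>0$. The exponent $-3/2$ is optimal, and transcendental exponents occur. We also prove that $\gamma$ is computable from a grammar and admits a fully polynomial randomized approximation scheme. Moreover, we determine the Parikh function of $L$ at every point, up to a factor $n^{O(\log n)}$, by means of finitely many computable concave functions on polyhedral cones.

# 1 Introduction

Let $A=\{a_1,\dots,a_t\}$ be an alphabet and let $\psi(w)=(|w|_{a_1},\dots,|w|_{a_t})$ be the Parikh vector of a word $w$. The *Parikh function*, the *counting function* and the *growth rate* of a language $L\subseteq A^*$ are

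$$f_L(v)=\mathrm{Card}(L\cap\psi^{-1}(v)),\qquad g_L(n)=\mathrm{Card}(L\cap A^n),\qquad \gamma=\limsup_{n\to\infty} g_L(n)^{1/n}.$$

The number $\log\gamma$ is called the *entropy* of $L$.

These objects are well understood for two families of context-free languages. The first consists of the sparse languages, those for which $g_L$ is polynomially bounded. D'Alessandro, Intrigila and Varricchio [10] described their Parikh functions by finitely many quasi-polynomials. Their proof removes ambiguity by passing to semi-linear sets, which is possible because a sparse context-free language is bounded.

The second family consists of the unambiguous languages. Their generating series are algebraic [8], and their entropy can be computed [21]. Banderier and Drmota [1] proved that, along suitable arithmetic progressions, $g_L(n)$ either vanishes or is equivalent to $\kappa\,\theta^n n^\alpha$, where the *critical exponent* $\alpha$ is a dyadic rational not smaller than $-3/2$.

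Outside these families, counting derivations does not count words. Flajolet [14] showed that the generating series may be transcendental. He asked which functions can occur, and in particular whether intermediate growth is possible. The main general result available is that the growth is either polynomial or exponential [5, 17, 26]. The alternative is decidable in polynomial time [16], and the dichotomy extends to pushdown automata with reversal-bounded counters [2]. In the exponential case, however, it says nothing about the value of $\gamma$ or about the ratio $g_L(n)/\gamma^n$.

In this paper we treat all context-free languages. First, we prove that $\psi(L)$ is a finite union of linear sets $b_i+M_i$, each carrying a computable, concave and homogeneous function $h_i$, in such a way that

$$n^{-C\log n}\,e^{h(v)}\le f_L(v)\le n^{C}e^{h(v)},\qquad h(v)=\max\{h_i(v-b_i)\mid v\in b_i+M_i\},\tag{1}$$

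for every $v\in\psi(L)$ whose coordinates have sum $n\ge2$ (Theorems 2 and 3). The same description holds for $g_L$ (Corollary 1). Thus a factor such as $e^{\sqrt n}$ or $e^{-\sqrt n}$ cannot occur in the asymptotics of $g_L$, whatever the value of $\gamma$. The classical dichotomy is the case $\gamma=1$.

Second, we prove that every infinite context-free language satisfies

$$\sum_{j\le n} j\,g_L(j)\,\gamma^{-j}\ \ge\ c\sqrt n\tag{2}$$

for some $c>0$ and all large $n$ (Theorem 4). Hence no critical exponent is smaller than $-3/2$, the exponent of the Dyck language. For instance, no context-free language, however ambiguous, counts planar maps. The other restriction found in [1] fails in general: we give context-free languages with a transcendental critical exponent (Theorem 5).

Third, we prove that the entropy is computable from an arbitrary context-free grammar. A randomized algorithm approximates it within $\varepsilon$ in time polynomial in $1/\varepsilon$ and in the size of the grammar (Theorem 7). For context-sensitive grammars the entropy is not computable [19].

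Our method is to cut derivation trees into fragments and to count the distinct yields of these. Once the lengths of the pieces are prescribed, reassembling them is injective. Ambiguity therefore costs only a polynomial factor for each cut.

Several ingredients have antecedents. Cutting trees gives lower bounds with a loss $n^{O(\log n)}$ for lattice trees (Janse van Rensburg [18]) and for polyominoes (Bui [6]). Rosenfeld [24] and Bui [7] proved the computability of a different growth rate defined over trees, that of nonnegative bilinear systems. The iterated rounding of Lemma 5 follows an idea of Karmarkar and Karp [20]. Lemma 7 is modelled on the mean-field inequalities for branched polymers [4, 25]. The randomized algorithm calls the approximation scheme of Meel and de Colnet [22] for a single value $g_L(n)$.

Two questions remain open. We do not know whether the factor $n^{-C\log n}$ in (1) can be replaced by $n^{-C}$ at every point. Nor do we know whether a critical exponent always exists along suitable progressions; inequality (2) does not require one.

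# 2 Preliminaries on context-free grammars

This section fixes the notation and describes how derivation trees are taken apart. Logarithms are natural, and $|x|$ is the $\ell^1$-norm of a vector $x$.

Throughout, $G=(V,A,P,S)$ is a grammar for $L$ in Chomsky normal form, in which every variable occurs in the derivation of some word. We disregard the empty word; its only effect is to add the set $\{0\}$ in Theorem 2. The letter $C$ denotes positive constants that depend only on $G$ and may change from line to line.

## 2.1 Production vectors

The *production vector* of a derivation tree is the vector $x\in\mathbb N^P$ in which $x(p)$ is the number of uses of $p$. We write $e_p$ and $e_X$ for unit vectors. Define a linear map $\partial:\mathbb R^P\to\mathbb R^V$ by

$$\partial e_p=e_X-e_{Y_1}-\dots-e_{Y_j},$$

where $X$ is the left side of $p$ and $Y_1,\dots,Y_j$ are the occurrences of variables in its right side.

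A vector is *realizable* if it is the production vector of a derivation tree of a terminal word from $S$. A set $Q\subseteq P$ is *connected* if the left side of each of its productions can be reached from $S$ by productions of $Q$. The following analogue of Euler's theorem holds for all context-free grammars, in normal form or not.

**Theorem 1** *(Esparza, [13, Theorem 3.1]) A vector $x\in\mathbb N^P$ is realizable if and only if $\partial x=e_S$ and the support of $x$ is connected.*

## 2.2 Fragments and schemes

We consider derivation trees with any variable at the root, whose leaves may be letters or variables. A leaf labelled by a variable is a *hole*. The word *node* is reserved for internal nodes, each of which is labelled by a production. The *size* of a tree is its number of nodes.

**Definition 1** *A* fragment *is a derivation tree with at least one node and at most two holes. Suppose that its root variable is $X$ and its yield is $u_0Y_1u_1\cdots Y_ju_j$, with $u_i\in A^*$, $Y_i\in V$ and $j\le2$. Its* shape *is*

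$$(X;\ Y_1,\dots,Y_j;\ |u_0|,\dots,|u_j|).$$

*Its* type *is the pair formed by its shape and its production vector.*

We only consider shapes and types of existing fragments. If $s$ is a shape or a type, $N(s)\ge1$ denotes the number of *distinct yields* of its fragments. The production vector of a type $s$ is denoted by $x_s$, so its size is $|x_s|$. Each production $p$ defines a type of size one, called *elementary*, with $x_s=e_p$ and $N(s)=1$.

**Definition 2** *A* scheme *is a finite rooted tree whose vertices are all labelled by shapes, or all by types. Each hole of the label of a vertex is either left open or assigned to one child, whose label has the variable of that hole as its root variable. Each child is assigned exactly one hole.*

Choose a yield for the label of each vertex, and substitute these yields into one another as the scheme prescribes. We say that the resulting sentential form is *produced* by the scheme. It derives from the root variable. If the labels are types $s_1,\dots,s_q$, it has a derivation tree with production vector $\sum_i x_{s_i}$.

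**Lemma 1** *A scheme with labels $s_1,\dots,s_q$ produces exactly $\prod_iN(s_i)$ sentential forms. Moreover, there are at most $(T+1)^{q+2}$ schemes with at most $q$ vertices, at most two open holes, and labels in a given set of $T$ elements.*

*Proof.* The labels prescribe the lengths of all the terminal factors. Hence the positions occupied by the contribution of each vertex depend only on the scheme, and the chosen yields can be read off the result. This proves the first claim.

For the second, list the labels in preorder, using an extra symbol for an open hole. The list determines the scheme, and no such list is a proper prefix of another. The lists therefore remain distinct when padded to length $q+2$. □

**Lemma 2** *Let $k\ge1$, and consider a fragment of size $m$ with $r$ marked nodes. It can be cut into at most $6(r+m/k)+13$ fragments of size at most $k$, so that each marked node is a fragment by itself.*

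*Proof.* We add marks in three stages. First, as long as possible, take a lowest node whose remaining subtree has at least $k$ nodes, mark it, and set that subtree aside. This adds at most $m/k$ marks. Afterwards, every connected set of unmarked nodes of the original tree has fewer than $k$ elements. Second, mark the parents of the holes. Third, close the set of marked nodes under lowest common ancestors, which at most doubles it. There are now $R\le2(r+m/k+2)$ marked nodes.

Take as pieces the single marked nodes and the connected components of unmarked nodes. The top of a component is the root or a child of a marked node, so there are at most $3R+1$ pieces.

A single node has at most two holes. The holes of a component correspond to marked children of its nodes. If there were two of these, their lowest common ancestor would be marked and would lie in the component, which is impossible. Thus every piece is a fragment. □

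# 3 On the number of words with a given production vector

For a realizable vector $x$, let $D(x)$ be the number of words of $L$ having at least one derivation tree with production vector $x$. We show that $\log D$ stays close to a single concave function.

**Lemma 3** *Let $x$ be realizable and let $s_1,\dots,s_q$ be types with $\sum_i x_{s_i}=x$. Suppose that the elementary type of each production in the support of $x$ occurs in this list. Then $D(x)\ge\prod_iN(s_i)$.*

*Proof.* Form an auxiliary grammar with axiom $S$ and one production $X\to \#_iY_1\cdots Y_j$ for each $i$. Here $\#_i$ is a new letter, and $X,Y_1,\dots,Y_j$ are the root variable and the holes of $s_i$.

Consider the vector that uses each auxiliary production once. Its image under the map $\partial$ of the auxiliary grammar is $\sum_i\partial x_{s_i}=e_S$. The root variable of each $s_i$ is the left side of a production in the support of $x$, so it can be reached from $S$ through the elementary types of the list.

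By Theorem 1, the types $s_1,\dots,s_q$ can be arranged into a scheme with root variable $S$ and no open hole. The claim follows from Lemma 1. □

**Definition 3** *For $x\in\mathbb R_{\ge0}^P$ and an integer $k\ge2$, let*

$$H_k(x)=\max\Big\{\sum_s\lambda_s\log N(s)\ \Big|\ \lambda_s\ge0,\ \sum_s\lambda_sx_s=x\Big\},\tag{3}$$

*where $s$ runs over the types of size at most $k$. Let $H(x)=\sup_kH_k(x)$.*

The linear program (3) is feasible, because of the elementary types. One has $0\le H_k(x)\le H_{k+1}(x)\le|x|\log t$. The functions $H_k$ and $H$ are positively homogeneous and superadditive. Hence they are concave, and nondecreasing in each coordinate.

**Lemma 4** *For all $x,y\in\mathbb R^P_{\ge0}$ and all integers $k,n\ge2$:*

1. $H(x)\le H_k(x)+C|x|(\log k)/k$;
2. $|H_k(x)-H_k(y)|\le C|x-y|\log k$;
3. *if $|x|,|y|\le n$, then* $|H(x)-H(y)|\le C(1+|x-y|)\log n$.

*The constants can be computed from $G$.*

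*Proof.* The number of types of size at most $k$ is smaller than

$$(\mathrm{Card}(V)+1)^3(k+1)^{3+\mathrm{Card}(P)}\le k^C.$$

Let $s$ be a type of any size $m$, and choose a fragment for each of its $N(s)$ yields. In all these fragments, either mark no node and set $r=0$, or mark the $r=x_s(p)$ nodes labelled by a fixed production $p$. Cut each fragment as in Lemma 2, and record the scheme formed by the types of the pieces.

By Lemma 1, at most $k^{C_0(r+m/k+1)}$ schemes arise, for a computable constant $C_0$. Together they produce all the yields of $s$. So one of them, with labels $s_i$, satisfies

$$\log N(s)\le\sum_i\log N(s_i)+C_0(r+m/k+1)\log k,\qquad \sum_ix_{s_i}=x_s.\tag{4}$$

To prove (1), mark no node. If $m>k$, then (4) gives

$$\log N(s)\le H_k(x_s)+2C_0|x_s|(\log k)/k.$$

This is trivially true for $m\le k$ as well. Multiply by $\lambda_s$, sum over $s$, and use superadditivity.

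To prove (2), let $m\le k$ and fix $p$. The marked nodes contribute $0$ to the first sum in (4), so

$$\log N(s)\le H_k\big(x_s-x_s(p)e_p\big)+3C_0\,x_s(p)\log k.$$

Indeed, this follows from (4) if $x_s(p)\ge1$, and is trivial otherwise. Summing along an optimal solution of (3), we get

$$H_k(x)\le H_k\big(x-x(p)e_p\big)+3C_0\,x(p)\log k.$$

As a function of $x(p)$ alone, $H_k$ is thus concave and nondecreasing, and its chords from $0$ have slope at most $3C_0\log k$. All its chords therefore have slope between $0$ and $3C_0\log k$. Changing one coordinate at a time proves (2).

Item (3) follows from the first two with $k=n$. □

In particular, $H$ is a locally uniform limit of continuous functions, so it is continuous.

**Lemma 5** *Let $x\in\mathbb N^P$ with $|x|\le n$ and $n\ge2$. There is a list of types $s_1,\dots,s_q$ such that*

$$\sum_ix_{s_i}=x,\qquad\sum_i\log N(s_i)\ge H(x)-C\log^2n.$$

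*Proof.* Let $d=\mathrm{Card}(P)$. If $|x|<4d$, then $H(x)\le4d\log t$, and elementary types suffice.

Otherwise put $k=\lfloor|x|/(2d)\rfloor$, so that $k\ge2$ and $k\ge|x|/(4d)$. The program (3) has $d$ equations, hence an optimal solution $\lambda$ with at most $d$ nonzero entries. Put $\lfloor\lambda_s\rfloor$ copies of each type $s$ in the list. The remainder is

$$x'=x-\sum_s\lfloor\lambda_s\rfloor x_s=\sum_s(\lambda_s-\lfloor\lambda_s\rfloor)x_s.$$

It belongs to $\mathbb N^P$ and satisfies $|x'|\le dk\le|x|/2$. The fractional parts are a feasible solution for $x'$. By Lemma 4(1),

$$H(x)\le H_k(x)+C\log n\le\sum_s\lfloor\lambda_s\rfloor\log N(s)+H(x')+C\log n.$$

Repeat the construction with $x'$. The first case is reached after at most $\log_2n$ rounds. □

**Lemma 6** *If $x$ is realizable, $|x|\le n$ and $n\ge2$, then*

$$H(x)-C\log^2n\le\log D(x)\le H(x).$$

*Proof.* The derivation trees of words of $L$ with production vector $x$ are the fragments of one type $s$, and $N(s)=D(x)$. This gives the upper bound.

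For the lower bound, let $Q$ be the support of $x$ and let $y=x-\sum_{p\in Q}e_p$. Apply Lemma 5 to $y$, and add to the list the elementary types of the productions of $Q$. Lemma 3 gives $\log D(x)\ge H(y)-C\log^2n$. Finally, $H(y)\ge H(x)-C\log n$ by Lemma 4(3). □

# 4 On the Parikh function of context-free languages

We now pass from productions to letters.

**Theorem 2** *Let $L$ be a context-free language. There exist finitely many vectors $b_i\in\mathbb N^t$, finitely generated submonoids $M_i$ of $\mathbb N^t$, and functions $h_i$ with the following properties:*

1. *$\psi(L)=\bigcup_i(b_i+M_i)$;*
2. *$h_i$ is continuous, nonnegative, concave and positively homogeneous on the real cone spanned by $M_i$;*
3. *the inequalities (1) hold for every $v\in\psi(L)$ with $n=|v|\ge2$.*

*Proof.* Let $\mu:\mathbb R^P\to\mathbb R^t$ be the linear map with $\mu e_p=\psi(a)$ if $p$ has the form $X\to a$, and $\mu e_p=0$ otherwise. For each connected set $Q$, put

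$$R_Q=\{x\in\mathbb N^P\mid \mathrm{supp}(x)=Q,\ \partial x=e_S\},$$

$$K_Q=\{z\in\mathbb R_{\ge0}^P\mid\mathrm{supp}(z)\subseteq Q,\ \partial z=0\},\qquad Z_Q=K_Q\cap\mathbb N^P.$$

By Theorem 1, the realizable vectors are exactly the elements of the sets $R_Q$. The monoid $Z_Q$ is finitely generated and spans the rational cone $K_Q$. The set $B_Q$ of minimal elements of $R_Q$ is finite, and $R_Q=B_Q+Z_Q$. Adding up the coordinates of $\partial x$ and of $\partial z$ gives

$$|x|=2|\mu x|-1\quad(x\in R_Q),\qquad|z|=2|\mu z|\quad(z\in K_Q).\tag{5}$$

Let $i$ run over the pairs $(Q,b)$ with $b\in B_Q$. Set $b_i=\mu b$ and $M_i=\mu(Z_Q)$. For $u\in\mu(K_Q)$, set

$$h_i(u)=\max\{H(z)\mid z\in K_Q,\ \mu z=u\}.\tag{6}$$

By (5), the maximum is taken over a compact set. Property 1 is clear, and $h_i$ inherits nonnegativity, concavity and homogeneity from $H$.

Let $h_{i,k}$ be defined by (6) with $H_k$ in place of $H$. It is the value of a linear program as a function of its right side, so it is continuous and piecewise linear. By (5) and Lemma 4(1),

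$$0\le h_i(u)-h_{i,k}(u)\le C|u|(\log k)/k.\tag{7}$$

Thus $h_i$ is continuous, and Property 2 holds.

Now let $v\in\psi(L)$ with $n=|v|\ge2$. By (5), at most $(2n)^{\mathrm{Card}(P)}$ realizable vectors satisfy $\mu x=v$. For one of them, $f_L(v)\le n^CD(x)$. Write $x=b+z$ with $b\in B_Q$ and $z\in Z_Q$, and let $i=(Q,b)$. Then $v\in b_i+M_i$. By Lemmas 6 and 4(3),

$$\log D(x)\le H(x)\le H(z)+C\log n\le h_i(v-b_i)+C\log n.$$

This proves the upper bound in (1).

Conversely, let $i=(Q,b)$ be any index with $v\in b_i+M_i$. Choose $z_0\in Z_Q$ with $\mu z_0=v-b_i$, and let $z$ attain the maximum (6) for $u=v-b_i$. Apply Lemma 11 of the Appendix to the matrix of $(\mu,\partial)$. It gives $z'\in Z_Q$ with $\mu z'=v-b_i$ and $|z-z'|\le C$. The vector $b+z'$ is realizable, and its image under $\mu$ is $v$. By Lemmas 6 and 4(3),

$$\log f_L(v)\ge\log D(b+z')\ge H(b+z')-C\log^2n\ge h_i(v-b_i)-C\log^2n.$$

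Taking the maximum over $i$ completes the proof. □

**Theorem 3** *The vectors $b_i$ and generators of the monoids $M_i$ can be computed from a grammar for $L$. The value of $h_i$ at any rational point of its domain can be computed to any prescribed precision.*

*Proof.* The sets $B_Q$ and generators of $Z_Q$ are obtained from the minimal solutions of systems of linear Diophantine equations, which are computable. The numbers $N(s)$ are found by listing the fragments of size at most $k$. Hence $h_{i,k}(u)$ can be approximated by linear programming, and (7) bounds the remaining error with a computable constant. □

**Corollary 1** *Let $L$ be a context-free language. There exist an integer $d\ge1$ and computable numbers $\gamma_0,\dots,\gamma_{d-1}\in\{0\}\cup[1,t]$ such that, for all large $n\equiv r\pmod d$,*

$$n^{-C\log n}\,\gamma_r^{\,n}\le g_L(n)\le n^C\gamma_r^{\,n}.$$

*In particular, $\gamma=\max_r\gamma_r$. If $L$ is infinite, then $g_L(n)\le n^C\gamma^n$ for all $n\ge2$.*

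*Proof.* Repeat the last two proofs with the length in place of $\psi$, that is, with $\mu e_p=1$ for each production $X\to a$. Each $M_i$ is now a submonoid of $\mathbb N$. The indices with $M_i=\{0\}$ concern only finitely many lengths. For the others, homogeneity gives $h_i(u)=u\log\theta_i$, where $\theta_i\in[1,t]$ is computable.

The sets $b_i+M_i$ are ultimately periodic, with a common period $d$. Let $\gamma_r$ be the largest $\theta_i$ such that $b_i+M_i$ contains all large $n\equiv r\pmod d$, or $0$ if there is no such index. The inequalities follow from (1). □

# 5 On the critical exponent

## 5.1 A sharp lower bound

Assume that $L$ is infinite, so that $\gamma\ge1$. A *context* of length $n$ is a quadruple $(X,Y,u,v)\in V\times V\times A^*\times A^*$ such that $X\Rightarrow^*uYv$ and $|uv|=n$. Derivations of length zero are allowed. Let $c_n$ be the number of contexts of length $n$. A context is counted once, however many derivations it has.

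**Lemma 7** *For every $n\ge1$,*

$$n\,c_n\le2t\sum_{i+j+l=n-1}c_i\,c_j\,c_l.$$

*Proof.* The left side counts contexts $(X,Y,u,v)$ with a distinguished position in $uv$. For each of them, choose a derivation tree of $uYv$ from $X$. The distinguished letter is generated by a production $U\to a$. The paths from the root to this letter and to the hole separate at a node $Z\to Z_1Z_2$.

Suppose that the position lies in $u$. The tree then provides derivations

$$X\Rightarrow^*u_0Zv_0,\qquad Z_1\Rightarrow^*u_1Uv_1,\qquad Z_2\Rightarrow^*u_2Yv_2,$$

with $u=u_0u_1av_1u_2$ and $v=v_2v_0$. These three contexts have total length $n-1$. Together with $a$, they determine the original context and the distinguished position. The case of a position in $v$ is symmetric, and accounts for the factor $2$. □

Put $\Gamma_n(z)=\sum_{j\le n}c_jz^j$.

**Lemma 8** *For every $n\ge0$, one has $\Gamma_n(1/\gamma)^2\ge\gamma(n+1)/(16t)$.*

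*Proof.* Let $z>0$ and $m>n$. Applying Lemma 7 to $c_{n+1},\dots,c_m$ gives

$$\Gamma_m(z)\le\Gamma_n(z)+\frac{2tz}{n+1}\,\Gamma_{m-1}(z)^3.\tag{8}$$

Suppose that $16tz\,\Gamma_n(z)^2\le n+1$. If $\Gamma_{m-1}(z)\le2\Gamma_n(z)$, then (8) gives $\Gamma_m(z)\le2\Gamma_n(z)$. By induction on $m$, the series $\sum_jc_jz^j$ converges.

On the other hand, a word $av\in L$ is determined by the letter $a$ and a context of the form $(S,U,\epsilon,v)$. Hence $g_L(j+1)\le t\,c_j$, and the series diverges for $z>1/\gamma$. So $16tz\,\Gamma_n(z)^2>n+1$ for every such $z$. Let $z$ tend to $1/\gamma$. □

**Theorem 4** *Let $L$ be an infinite context-free language with growth rate $\gamma$. There is $c>0$ such that (2) holds for all large $n$. Consequently,*

$$\limsup_{n\to\infty}\ g_L(n)\,\gamma^{-n}\,n^{3/2}>0.$$

*Proof.* For each pair $X,Y$ of variables, fix derivations $S\Rightarrow^*w_1Xw_2$ and $Y\Rightarrow^*w$, with $w_1,w_2,w\in A^*$. Let $d_{XY}=|w_1ww_2|\ge1$, and let $d$ be the largest of these numbers.

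Given $X$ and $Y$, a context $(X,Y,u,v)$ is determined by $|u|$ and by the word $w_1uwvw_2$ of $L$. Therefore

$$c_j\le\sum_{X,Y}(j+d_{XY})\,g_L(j+d_{XY}),$$

and so

$$\Gamma_n(1/\gamma)\le\mathrm{Card}(V)^2\,\gamma^d\sum_{j\le n+d}j\,g_L(j)\,\gamma^{-j}.$$

Lemma 8 now gives (2). If $g_L(j)\gamma^{-j}$ were $o(j^{-3/2})$, the sum in (2) would be $o(\sqrt n)$, a contradiction. □

For the Dyck language on one pair of parentheses, $g_L(2n)$ is the $n$-th Catalan number and $\gamma=2$. The sum in (2) then has order exactly $\sqrt n$, so both assertions are sharp.

**Corollary 2** *Let $(m_n)$ be a sequence of positive integers with $m_n=\Theta(\theta^nn^\alpha)$ and $\alpha<-3/2$. Let $d\ge1$ and $r\ge0$ be integers. No context-free language satisfies $g_L(dn+r)=\Theta(m_n)$.*

*Proof.* Otherwise $L\cap A^r(A^d)^*$ would be an infinite context-free language with growth rate $\theta^{1/d}$, contradicting Theorem 4. □

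**Example** The number of rooted planar maps with $n$ edges has order $12^nn^{-5/2}$ [27]. Thus these maps cannot be encoded bijectively by the words of length $dn+r$ of a context-free language. For unambiguous languages this was shown in [1].

## 5.2 Transcendental exponents

We use two results from probability theory.

**(a)** (Denisov and Wachtel, [11, Theorem 1 and Example 2].) Consider a random walk in $\mathbb Z^2$ with bounded steps of mean zero, whose coordinates have variance $1$ and correlation $\rho\in(-1,1)$. Suppose that the step $(1,1)$ has positive probability. Let $\tau$ be the first time at which the walk, started at $(1,1)$, leaves the open positive quadrant. Then

$$\Pr(\tau>n)\sim\kappa\,n^{-\beta},\qquad\beta=\frac{\pi}{2\arccos(-\rho)},\qquad\kappa>0.$$

**(b)** (Garsia and Lamperti, [15].) Let $\tau$ be a positive integer random variable with $\Pr(\tau=1)>0$ and $\Pr(\tau>n)\sim\kappa n^{-\beta}$, where $\kappa>0$ and $1/2<\beta<1$. The probability that $n$ is a partial sum of a sequence of independent copies of $\tau$ is equivalent to $\frac{\sin\pi\beta}{\pi\kappa}\,n^{\beta-1}$.

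Write a rational number $\rho\in(0,1)$ as $(p-q)/(p+q)$, with integers $p>q\ge1$. Take an alphabet with $t=2(p+q)$ letters. Define a morphism $\chi=(\chi_1,\chi_2):A^*\to\mathbb Z^2$ that sends $p$ letters to each of $(1,1)$ and $(-1,-1)$, and $q$ letters to each of $(1,-1)$ and $(-1,1)$.

For $i=1,2$, let $E_i$ be the set of words $w$ such that $\chi_i(w)=-1$ and $\chi_i(u)\ge0$ for every proper prefix $u$ of $w$. Each $E_i$ is a one-counter language, so

$$L_\rho=(E_1\cup E_2)^*$$

is context-free. Let $T$ be the prefix code formed by the words $w$ such that $\chi(w)\notin\mathbb N^2$ and $\chi(u)\in\mathbb N^2$ for every proper prefix $u$ of $w$.

**Lemma 9** $L_\rho=T^*$.

*Proof.* Clearly $T\subseteq E_1\cup E_2$. Conversely, let $w\in E_i$ and write $w=uv$, where $u$ is the longest prefix of $w$ in $T^*$. If $v$ is nonempty, then $\chi_i(u)\ge0$, so $\chi_i(v)<0$. Then $v$ has a prefix in $T$, against the choice of $u$. Hence $w\in T^*$. □

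**Theorem 5** *For each rational $\rho\in(0,1)$ there is $c>0$ such that*

$$g_{L_\rho}(n)\sim c\,t^n\,n^{\alpha},\qquad\alpha=\frac{\pi}{2\arccos(-\rho)}-1.$$

*If $\rho\ne1/2$, then $\alpha$ is transcendental.*

*Proof.* Independent uniform letters define, through $\chi$, a walk as in (a). The time $\tau$ is the length of the prefix that belongs to $T$. We have $\Pr(\tau=1)>0$, and $1/2<\beta<1$ because $0<\rho<1$.

Since $T$ is a prefix code, Lemma 9 shows that $g_{L_\rho}(n)/t^n$ is the probability considered in (b). This gives the asymptotic formula.

Let $\omega=\arccos(-\rho)/\pi$. The only rational values of the cosine at rational multiples of $\pi$ are $0,\pm1/2,\pm1$, so $\omega$ is irrational if $\rho\ne1/2$. The number $(-1)^\omega=e^{i\pi\omega}$ is algebraic. By the Gelfond–Schneider theorem, $\omega$ is transcendental, and hence so is $\alpha$. Both facts from number theory can be found in [23]. □

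For instance, $\rho=1/3$ gives a language on six letters with $\alpha\approx-0.178$. Irrational exponents of quadrant walks were used in [3] to prove that certain series are not D-finite. The renewal times above are a discrete version of the ancestor-free times of [12]. Lemma 9 shows that they can be recognized with a single stack.

# 6 On the computation of the growth rate

In this section the grammar is part of the input, so the dependence on $G$ must be made explicit. We work with shapes, which are far fewer than types.

Assume that $L$ is infinite. For a shape $\sigma=(X;Y_1,\dots,Y_j;l_0,\dots,l_j)$, put

$$\ell(\sigma)=l_0+\dots+l_j,\qquad\partial\sigma=e_X-e_{Y_1}-\dots-e_{Y_j}.$$

For $k\ge1$, let $\Sigma_k$ be the set of shapes with $\ell(\sigma)\le k$. Then

$$\mathrm{Card}(\Sigma_k)+1\le(\mathrm{Card}(V)+1)^3(k+1)^3.\tag{9}$$

Consider the linear program

$$\eta_k=\max\Big\{\sum_{\sigma\in\Sigma_k}y_\sigma\log N(\sigma)\ \Big|\ y_\sigma\ge0,\ \sum_\sigma y_\sigma\,\partial\sigma=0,\ \sum_\sigma y_\sigma\,\ell(\sigma)=1\Big\}.\tag{10}$$

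Since $L$ is infinite, there is a derivation $X\Rightarrow^+uXv$ with $uv\in A^+$. The shapes of its single nodes give, after scaling, a feasible point. The objective is bounded because $\log N(\sigma)\le\ell(\sigma)\log t$. So the maximum exists and is attained at a vertex, which is rational.

**Lemma 10** *For every $k\ge1$,*

$$\eta_k\le\log\gamma\le\eta_k+\frac{36\log\big((\mathrm{Card}(V)+1)(k+1)\big)}{k}.$$

*Proof.* Clear the denominators of a rational optimal solution. We obtain a finite multiset of shapes with $\sum\partial\sigma=0$ and $\sum\log N(\sigma)=\eta_k\sum\ell(\sigma)$.

Each variable occurs in this multiset as often at a root as in a hole. Match the roots bijectively with holes carrying the same variable. Every member now has exactly one parent, so every connected component contains exactly one cycle. Undoing one link of this cycle turns the component into a scheme whose only open hole carries the root variable. Its total length is positive, since $G$ is in Chomsky normal form.

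One of these schemes, say with root variable $X$ and total length $l$, satisfies $\sum\log N(\sigma)\ge\eta_kl$. Nest $m$ copies of it, and complete the result by fixed derivations $S\Rightarrow^*w_1Xw_2$ and $X\Rightarrow^*w$. Lemma 1 gives

$$g_L(ml+|w_1ww_2|)\ge e^{\eta_kml}$$

for all $m\ge1$. Hence $\eta_k\le\log\gamma$.

For the other inequality, linear programming duality provides $\varphi\in\mathbb R^V$ such that

$$\log N(\sigma)\le\eta_k\,\ell(\sigma)+\varphi\cdot\partial\sigma\qquad(\sigma\in\Sigma_k).\tag{11}$$

A word of $L$ of length $n$ has a derivation tree of size $2n-1$. By Lemma 2, the word is produced by a scheme with root variable $S$, no open hole, at most $12n/k+13$ vertices, and labels in $\Sigma_k$.

Along such a scheme, the vectors $\partial\sigma$ add up to $e_S$ and the lengths add up to $n$. By (11), it produces at most $e^{\eta_kn+\varphi(S)}$ words. Counting the schemes by Lemma 1, we get

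$$g_L(n)\le(\mathrm{Card}(\Sigma_k)+1)^{12n/k+15}\;e^{\eta_kn+\varphi(S)}.$$

Take $n$-th roots, let $n$ tend to infinity, and use (9). □

The coefficients of (10) can be estimated by means of the following result.

**Theorem 6** *(Meel and de Colnet, [22]) There is a randomized algorithm that, given a context-free grammar, a length $n$ and $\varepsilon,\delta\in(0,1)$, estimates the number of generated words of length $n$ within a factor $1\pm\varepsilon$, with probability at least $1-\delta$. Its running time is polynomial in the size of the grammar, $n$, $1/\varepsilon$ and $\log(1/\delta)$.*

**Theorem 7** *Given a context-free grammar generating an infinite language and a rational $\varepsilon\in(0,1)$, a rational number $\eta$ with $|\eta-\log\gamma|\le\varepsilon$ can be computed:*

1. *deterministically, in time polynomial in the size of the grammar when the alphabet and $\varepsilon$ are fixed;*
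2. *with probability at least $1-\delta$, in time polynomial in the size of the grammar, $1/\varepsilon$ and $\log(1/\delta)$.*

*Proof.* Both algorithms consist of four steps.

**Step 1.** Put the grammar in Chomsky normal form and delete the useless variables, in polynomial time. Choose $k=O(\varepsilon^{-1}\log(2\,\mathrm{Card}(V)/\varepsilon))$ so that the error term of Lemma 10 is at most $\varepsilon/2$.

**Step 2.** List the tuples $(X;Y_1,\dots,Y_j;l_0,\dots,l_j)$ with $j\le2$ and $\sum_i l_i\le k$. Discard those of the form $(X;Y;0,0)$, which are not shapes. The yields corresponding to any other tuple are the sentential forms derived from $X$ that lie in $A^{l_0}Y_1A^{l_1}\cdots Y_jA^{l_j}$. They all have the same length. Treating the holes as new letters, the usual product with a finite automaton gives a grammar of polynomial size for them. Emptiness tests then determine $\Sigma_k$.

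**Step 3.** If $\ell(\sigma)=0$, then $\log N(\sigma)=0$. For each other $\sigma\in\Sigma_k$, compute a rational number within $\varepsilon/2$ of $\log N(\sigma)$.

In the deterministic algorithm, parse each of the at most $t^k$ candidate yields. For fixed $t$ and $\varepsilon$, the number $t^k$ is polynomial in $\mathrm{Card}(V)$. In the randomized algorithm, apply Theorem 6 with relative error $\varepsilon/8$ and failure probability $\delta/\mathrm{Card}(\Sigma_k)$.

**Step 4.** Solve (10) with these approximate coefficients, in polynomial time, and return its value $\eta$.

At every feasible point, the entries $y_\sigma$ with $\ell(\sigma)\ge1$ have sum at most $1$. Hence $|\eta-\eta_k|\le\varepsilon/2$, and Lemma 10 completes the proof. □

**Remark 1** Approximation cannot be replaced by exact comparison. Let $\#$ be a new letter and let $F(z)=\sum_n g_L(n)z^n$. The generating series of $(L\#)^*$ is $1/(1-zF(z))$. If $L=A^*$, the growth rate of $(L\#)^*$ is $t+1$. Otherwise $zF(z)<1$ at $z=1/(t+1)$, and also slightly beyond, so the growth rate is smaller. Since universality is undecidable for context-free grammars, so is the equality of the growth rate with a given integer.

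**Remark 2** The language $((L\cap A^n)\#)^*$ has a grammar of polynomial size and has growth rate $g_L(n)^{1/(n+1)}$. A deterministic version of Theorem 7(2) would therefore derandomize Theorem 6, and the proof above gives the converse. A running time polynomial in $\log(1/\varepsilon)$ would allow one to compute $g_L(n)$ exactly, which is $\#\mathrm P$-hard (see [22]).

# Appendix of Section 4

The next lemma is a standard proximity argument from integer programming (*cf.* [9]).

**Lemma 11** *Let $E$ be an integer matrix with $d$ columns. There is a constant $C_E$ with the following property. If $z_0\in\mathbb N^d$ and $z\in\mathbb R_{\ge0}^d$ satisfy $Ez=Ez_0$, then there is $z'\in\mathbb N^d$ such that $Ez'=Ez$, $|z-z'|\le C_E$, and each coordinate of $z'$ lies between the corresponding coordinates of $z_0$ and $z$.*

*Proof.* Impose on each coordinate one of the conditions $\ge0$, $\le0$, $=0$. The vectors of the kernel of $E$ that satisfy these conditions form a rational polyhedral cone. Fix finitely many integer generators for each of these $3^d$ cones, and let $B$ bound their norms.

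Consider the cone determined by the signs of $z-z_0$. By Carathéodory's theorem, $z-z_0=\sum_j\alpha_jy_j$, with $\alpha_j\ge0$ and at most $d$ generators $y_j$ of that cone. Put

$$z'=z_0+\sum_j\lfloor\alpha_j\rfloor\,y_j.$$

Then $z'$ is integral, $Ez'=Ez_0$, and $|z-z'|\le dB$. In each coordinate, all the $y_j$ are zero or have the sign of $z-z_0$. Hence each coordinate of $z'$ lies between those of $z_0$ and $z$, and in particular is nonnegative. □
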